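\documentclass[10pt, reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\epsilon}
\newcommand{\pa}{\partial}
\newcommand{\ls}{\lesssim}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[KdV limit for finite-energy water waves]{On the Korteweg-de Vries limit for finite-energy water waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We justify the Korteweg-de Vries (KdV) approximation for finite-energy weak solutions of the water wave problem in a three-dimensional canal. The flow may carry vorticity, its surface may break, and the banks may slope. If the initial state is close in energy to two long waves with profiles in $H^{3/4}$, then every weak solution obeying the energy inequality follows the corresponding KdV waves, on a time interval logarithmically longer than the KdV time scale. On the KdV time scale, the same holds for generic profiles in $L^2$. The exponent $3/4$ is sharp: for each $s<3/4$, there is a profile in $H^s$ whose wave is completely absorbed in an energy-conserving weak solution.
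\end{abstract}

\maketitle

\section{Introduction}

The Korteweg-de Vries (KdV) equation was proposed to explain long waves on the water in a canal. Its derivation from the Euler equations was made rigorous by Craig \cite{Cr} and Schneider--Wayne \cite{SW}, and was extended in \cite{BCL,AL}. These results concern irrotational flows whose surface is a graph, and they rest on bounds for many derivatives of the exact solution. For canals whose section is not a rectangle, the long wave theory goes back to the formal work of Peters \cite{Pet} and Peregrine \cite{Per}. We know of no justification of the time-dependent approximation in that case.

For semilinear models, much less regularity is needed. Hong--Kwak--Yang \cite{HKY} derived KdV from the Fermi-Pasta-Ulam system for profiles in $H^s$, $s>\frac34$. Hong--Yang \cite{HY} reached $s>0$ for the good Boussinesq equation, and they asked for a theory at the level of the conserved energy, valid on longer time intervals. Since then, Hong--Jang \cite{HJ} have obtained logarithmically long times, Koch--Liu \cite{KL} have treated the lattice in $L^2$ on arbitrary KdV time intervals, and Harrop-Griffiths \cite{HG} has treated the Boussinesq equation in $H^{-1/2}$. All of these works use a well-posedness theory which is uniform in the small parameter. For water waves, no such theory is available near the energy level.

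In this article, we take up the energy class question for the water wave problem itself. The canal is $\cC=\R_x\times D$, where $D\subset\R^2_{y,z}$ is a Lipschitz domain with piecewise smooth boundary. We assume that $D_-=D\cap\{z<0\}$ is a bounded Lipschitz domain and that, for some $z_0,z_1>0$,
$$D\cap\{z>-z_0\}=\{z>-z_0,\ y_-(z)<y<y_+(z)\},$$
where $y_-<y_+$ are smooth and are constant for $z\ge z_1$. Let $b=y_+-y_-$ be the width, and let $\Gamma=D\cap\{z=0\}$ be the waterline. Units are chosen so that gravity and the mean depth $|D_-|/b(0)$ equal one. Let $\Phi$ solve
\begin{equation}\label{Phi}
\Delta\Phi=1\ \text{ in }D_-,\qquad \pa_z\Phi=1\ \text{ on }\Gamma,\qquad \pa_n\Phi=0\ \text{ on }\pa D_-\setminus\overline\Gamma,\qquad \int_{D_-}\Phi=0 .
\end{equation}
Our standing assumption is that $\Phi\in C^{2,\gamma}(\overline{D_-})$ for some $\gamma\in(0,1)$; see Remark \ref{rem:sections} for examples.

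If the water occupies $\Omega(t)\subset\cC$ and $\rho=\one_{\Omega(t)}$, then the equations of motion are
\begin{equation}\label{Euler}
\pa_t\rho+\dv(\rho u)=0,\qquad \pa_t(\rho u)+\dv(\rho u\otimes u)+\nabla(\rho p)=-\rho e_3,
\end{equation}
with $\dv u=0$ in $\Omega(t)$ and no flux through the walls. The conditions on the free surface are contained in \eqref{Euler}. The state of rest is $\rho_*=\one_{\{z<0\}}$. We work with \emph{dissipative solutions} $(\rho,u,\cR)$, where $0\le\rho\le1$ and $\cR\geq0$ is a possible Reynolds stress (Definition \ref{def:sol}). This class contains all classical solutions, and all weak solutions of \eqref{Euler} obeying the energy inequality; for these, $\cR=0$. A global dissipative solution exists for all finite-energy data (Proposition \ref{prop:exist}).

The KdV equations of the canal are
\begin{equation}\label{KdV}
2\pa_\tau w^\pm\pm\big(\alpha w^\pm\pa_Xw^\pm+\beta\pa_X^3w^\pm\big)=0,\qquad \alpha=3-\frac{b'(0)}{b(0)},\quad \beta=\frac1{b(0)}\int_{D_-}|\nabla\Phi|^2 .
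\end{equation}
They are globally well-posed in $L^2$ \cite{Bo}. For $0<\ep\ll1$, they predict the elevation and the velocity
$$\zeta_w=\ep^2(w^++w^-),\qquad v_w=\ep^2(w^+-w^-),\qquad\text{where } w^\pm=w^\pm\big(\ep^3t,\ep(x\mp t)\big).$$
Such waves have energy of order $\ep^3$. We measure the error by
\begin{equation}\label{distance}
d_\ep(t)^2=\frac1{\ep^3}\int_{\overline\cC}\Big\{\frac\rho2\,|u-\rho_*v_we_1|^2+\frac12\tr\cR+\big|\rho-\one_{\{z<\zeta_w\}}\big|\,|z-\zeta_w|\Big\},
\end{equation}
and $d_\ep(0)$ is computed from the initial data. When the walls are vertical and the surface is a graph $z=\eta$, the last term is $\frac12\iint(\eta-\zeta_w)^2\,dxdy$, as long as $\zeta_w$ stays above the bottom.

\begin{theorem}[Korteweg-de Vries limit for finite-energy water waves]\label{main}
Let $w^\pm$ solve \eqref{KdV} with initial data $w_0^\pm$.

$(i)$ Suppose that $\|w_0^\pm\|_{H^{3/4}}\le R$. There exist $a=a(D)>0$ and $C,\ep_0>0$, depending only on $D$ and $R$, such that for $\ep\le\ep_0$, every dissipative solution satisfies
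\begin{equation}\label{main est}
d_\ep(t)\le Ce^{C\ep^3t}\big(d_\ep(0)+\ep^a\big)\qquad\text{for a.e. }t\ge0\text{ in its interval of existence.}
\end{equation}

$(ii)$ There is a dense $G_\delta$ set $\mathcal G\subset L^2\times L^2$, containing $H^{3/4}\times H^{3/4}$, with the following property. If $(w_0^+,w_0^-)\in\mathcal G$ and $T>0$, then for every family of dissipative solutions on $[0,T/\ep^3]$,
\begin{equation}\label{stable}
\lim_{\ep\to0}d_\ep(0)=0\quad\Longrightarrow\quad\lim_{\ep\to0}\|d_\ep\|_{L^\infty(0,T/\ep^3)}=0 .
\end{equation}
\end{theorem}

\begin{theorem}[Sharpness of the exponent]\label{sharp}
Let $D$ be rectangular and $0\le s<\frac34$. There exist a nonzero $w_0^+\in H^s$ and, for all small $\ep$, a weak solution of \eqref{Euler} on $[0,2/\ep^3]$ with the following properties. Its velocity is bounded, its free surface is a smooth graph $z=\eta_\ep(t,x)$, and its energy equals the initial energy for a.e.\ $t$. Moreover, with $w_0^-=0$,
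$$\lim_{\ep\to0}d_\ep(0)=0,\qquad\text{but}\qquad\lim_{\ep\to0}\ \sup_{1\le\ep^3t\le2}\ep^{-\frac32}\|\eta_\ep(t)\|_{L^2}=0 .$$
Since KdV conserves the $L^2$-norm, \eqref{stable} fails.
\end{theorem}

\begin{remark}[Regularity and time scale]
$(i)$ No derivative of the exact solution enters Theorem \ref{main}. To our knowledge, the result is new even for two-dimensional irrotational classical solutions. It shows that a perturbation of energy $o(\ep^3)$ cannot disturb the KdV wave on the KdV time scale, even if it causes the surface to overturn or splash.\\
$(ii)$ If $d_\ep(0)$ is bounded by a positive power of $\ep$, then \eqref{main est} justifies KdV up to times $c\,\ep^{-3}\log\frac1\ep$. The exponent $a$ is small, and we do not optimize it.\\
$(iii)$ The solutions in Theorem \ref{sharp} are not irrotational, and only their total energy is controlled. We do not know whether \eqref{stable} holds for all $L^2$ profiles if one admits only classical solutions.
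\end{remark}

\begin{remark}[Cross-sections]\label{rem:sections}
For a rectangle, $\Phi=\frac12(z+1)^2-\frac16$, $\alpha=3$ and $\beta=\frac13$. For a triangular $D_-$ with apex $(0,-2)$, $\Phi=\frac14(y^2+(z+2)^2)+\text{const}$. The standing assumption also holds for every smooth bed which meets the waterline at acute angles, by the regularity theory for corners \cite{Ko,Gr}, or along vertical segments, by reflection.
\end{remark}

The proof of Theorem \ref{main} uses the relative energy method \cite{Da,Li,BDS}, with Reynolds stresses in the spirit of \cite{DM}. Han-Kwan \cite{HK} used this method to derive smooth KdV waves from a kinetic model, and Fischer--Hensel \cite{FH} applied it to viscous two-phase flows. Weighting the difference of two fluid domains by the pressure also appears in the distance functional of Ifrim--Pineau--Tataru--Taylor \cite{IPTT}. Our task is to construct, on the whole canal including the air above the water, a comparison flow for which the relative energy grows only at the rate $\ep^3(1+\|\pa_Xw^\pm\|_{L^\infty})$. The Strichartz estimate then yields the exponent $\frac34$. For Theorem \ref{sharp}, we show that a Reynolds stress can feed on a sequence of wave packets which saturate that estimate. The stress is then removed by the convex integration of De Lellis and Sz\'ekelyhidi \cite{DS}.

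\subsection{Notations}
The slow variables are $X=\ep x$, $\theta=\ep t$ and $\tau=\ep^3t$. Letter subscripts denote derivatives, and numerical subscripts on vectors denote components; a vector in the $(y,z)$-plane is written $V=(V_2,V_3)$. We put $\nabla^\perp=(-\pa_z,\pa_y)$ and $f_+=\max\{f,0\}$. Integrals without a stated domain or variable are over $\overline\cC$. The constant in $A\ls B$ may depend on $D$ and $R$, but not on $\ep$, on time, or on the dissipative solution.

\section{Outline of Proof}

\subsection{Reformulation of the water wave problem}
A \emph{test field} is a compactly supported $C^1$ vector field on $[0,T_*]\times\overline\cC$ which is divergence free and tangent to $\pa\cC$. Testing \eqref{Euler} with such a field removes the pressure. Note also that $\int\rho_*\varphi_3=\int\varphi\cdot\nabla\min\{z,0\}=0$ for a test field $\varphi$.

\begin{definition}\label{def:sol}
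Let $0\le\rho^{in}\le1$ and $E^{in}:=\int\frac12\rho^{in}|u^{in}|^2+(\rho^{in}-\rho_*)z<\infty$. A \emph{dissipative solution} on $[0,T_*]$ with data $(\rho^{in},u^{in})$ consists of measurable $\rho$ and $u$, with $0\le\rho\le1$, and a weakly measurable family $\cR(t)$ of positive semidefinite matrix-valued measures on $\overline\cC$. We require that for every $\psi\in C^1_c([0,T_*]\times\overline\cC)$, every test field $\varphi$ and a.e.\ $t$,
\begin{align}
\Big[\int(\rho-\rho_*)\psi\Big]_0^t&=\int_0^t\!\!\int(\rho-\rho_*)\psi_t+\rho u\cdot\nabla\psi,\label{mass}\\
\Big[\int\rho u\cdot\varphi\Big]_0^t&=\int_0^t\!\!\int\rho u\cdot\varphi_t+(\rho u\otimes u+\cR):\nabla\varphi-(\rho-\rho_*)\varphi_3,\label{mom}\\
E(t)&:=\int\tfrac12\rho|u|^2+\tfrac12\tr\cR+(\rho-\rho_*)z\ \le\ E^{in}.\label{energy}
\end{align}
The brackets at time $0$ are evaluated on the data. Note that $(\rho-\rho_*)z\ge0$.
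\end{definition}

\begin{proposition}\label{prop:exist}
For all finite-energy data, there is a dissipative solution defined for all $t\ge0$.
\end{proposition}

Theorem \ref{main} will follow from a criterion which involves only the KdV solution.

\begin{theorem}[Reformulated KdV limit]\label{criterion}
Let $w^\pm\in C([0,T];L^2)$ solve \eqref{KdV} in the sense of distributions, with $\|w^\pm(\tau)\|_{L^2}\le R$. Put
$$\Lambda(\tau)=1+\sum_\pm\|w^\pm_X(\tau)\|_{L^\infty},\qquad\omega(\lambda)=\sup_{\tau\le T,\ |Y|\le\lambda}\ \sum_\pm\|w^\pm(\tau,\cdot+Y)-w^\pm(\tau)\|_{L^2},$$
and suppose that $\Lambda\in L^1(0,T)$. There exist $a=a(D)>0$ and $C,\ep_0>0$, depending only on $D$ and $R$, such that for $\ep\le\ep_0$, every dissipative solution on $[0,T/\ep^3]$ satisfies
$$d_\ep(t)\le C\exp\Big(C\int_0^{\ep^3t}\Lambda\,d\tau\Big)\big(d_\ep(0)+\omega(\ep^a)+\ep^a\big)\qquad\text{for a.e. }t.$$
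\end{theorem}

\subsection{The auxiliary Boussinesq system}
Let $\bar h=\alpha-2$. From mollified KdV waves, we first build a solution of
\begin{equation}\label{Bous}
\boxed{\quad\begin{aligned}
v_\theta+\zeta_X+\ep^2vv_X&=\ep^2r_1,\\
\zeta_\theta+v_X+\ep^2\big(\bar h\,\zeta v_X+v\zeta_X+\beta v_{XXX}\big)&=\ep^2r_2,
\end{aligned}\quad}
\end{equation}
with small $r_1,r_2$. We then lift $(\zeta,v)$ to a divergence free velocity $U$ and a pressure $P=\Pi-z$ on all of $\cC$, and regard $\{P>0\}$ as the approximate fluid domain. The errors in the momentum equation and in the kinematic condition are
\begin{equation}\label{FG}
F=U_t+U\cdot\nabla U+\nabla\Pi,\qquad G=P_t+U\cdot\nabla P .
\end{equation}
Since the exact solution may throw water to any height, $U$ has to be controlled in the air as well. A cut-off at height $O(1)$ would create a shear of size $\ep^2$, which is too large. Instead, each frequency of $v$ is cut off at the height of its own wavelength.

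\subsection{Outline of the paper}
Section \ref{sec:rel} contains the relative energy inequality and the proof of Proposition \ref{prop:exist}. The comparison flow is constructed in Section \ref{sec:app}. Theorems \ref{criterion} and \ref{main} are proved in Section \ref{sec:proof}, and Theorem \ref{sharp} in Section \ref{sec:sharp}.

\section{Estimates for dissipative solutions}\label{sec:rel}

\subsection{Relative energy inequality}
Given $0\le\rho\le1$ and a function $P$, we write
$$e(P)=P_+-\rho P=|\rho-\one_{\{P>0\}}|\,|P|.$$

\begin{lemma}\label{lem:pot}
Suppose that $P$ is defined for all $z\in\R$ and that $P_z\le-\frac12$. Let $g=g(x)\ge0$ and $\kappa>0$. Then
\begin{equation}\label{pot1}
\int|\rho-\one_{\{P>0\}}|\,g\le\kappa\int e(P)+C\kappa^{-1}\|g\|_{L^2_x}^2 .
\end{equation}
If $|P'-P|\le g$, then
\begin{equation}\label{pot2}
\int e(P')\le2\int e(P)+C\|g\|_{L_x^2}^2 .
\end{equation}
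\end{lemma}

\begin{proof}
Since the width of $D$ is bounded, the set $\{|P|\le\lambda\}$ has area $O(\lambda)$ in each cross-section. For \eqref{pot1}, split the integral according to whether $g\le\kappa|P|$. For \eqref{pot2}, note that $e(P')\le2e(P)$ where $|P|>g$, and $e(P')\le2g$ elsewhere.
\end{proof}

An \emph{envelope} is a function $\mathfrak e(t,x)$ in $L^\infty_t(L^2_x\cap L_x^\infty)$. We call a $C^1$ pair $(U,\Pi)$ a \emph{comparison flow} if it and its first derivatives in space and time are bounded by an envelope, and if $U$ is a pointwise limit of test fields, together with first derivatives and under a common envelope. We set $P=\Pi-z$, $\bar\rho=\one_{\{P>0\}}$ and
$$\cE(t)=\int\tfrac12\rho|u-U|^2+\tfrac12\tr\cR+e(P).$$

\begin{proposition}[Relative energy inequality]\label{prop:rel}
For a dissipative solution and a comparison flow, with $F,G$ as in \eqref{FG}, we have for a.e.\ $t$
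$$\cE(t)\le\cE(0)+\int_0^t\!\!\int-\big(\rho(u-U)\otimes(u-U)+\cR\big):\nabla U-\rho(u-U)\cdot F+(\bar\rho-\rho)G .$$
\end{proposition}

\begin{proof}
By \eqref{energy} and \eqref{pot1} with $P=-z$, the integrals $\int|\rho-\rho_*|\mathfrak e$ and $\int\rho\,\mathfrak e^2$ are bounded for any envelope $\mathfrak e$. By truncation and dominated convergence, we may therefore take $\psi=\Pi$ and $\psi=\frac12|U|^2$ in \eqref{mass}, and $\varphi=U$ in \eqref{mom}. Write
$$\cE=E-\int\rho u\cdot U+\frac12\int\rho|U|^2-\int(\rho-\rho_*)\Pi+\int(P_+-\rho_*P).$$
The first term does not exceed its initial value. The time derivative of the second and third terms together is
$$-\int\rho(u-U)\cdot(U_t+u\cdot\nabla U)-\int\cR:\nabla U+\int(\rho-\rho_*)U_3,$$
and that of the last two terms is $\int(\bar\rho-\rho)\Pi_t-\int\rho u\cdot\nabla\Pi$. Since $U$ is a limit of test fields,
$$0=\int U\cdot\nabla\big(P_+-(-z)_+\big)=\int\bar\rho\,U\cdot\nabla\Pi-\int(\bar\rho-\rho_*)U_3 .$$
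Adding these three expressions and using $G=\Pi_t+U\cdot\nabla\Pi-U_3$, we obtain the inequality.
\end{proof}

\subsection{Proof of Proposition \ref{prop:exist}}
We use the semi-Galerkin scheme for inhomogeneous fluids (cf.\ \cite[Chapter 2]{Li}). Choose a sequence of time-independent test fields such that every such field is the $C^1$-limit of a subsequence with supports in a common compact set. Let $\mathcal V_n$ be the span of the first $n$ of them. We seek $u^n(t)\in\mathcal V_n$, with $\rho^n$ transported from $\rho^{in}$ by the flow of $u^n$, such that for all $\varphi\in\mathcal V_n$,
$$\frac d{dt}\int\big(\rho^n+\tfrac1n\big)u^n\cdot\varphi=\int\big(\rho^n+\tfrac1n\big)u^n\otimes u^n:\nabla\varphi-(\rho^n-\rho_*)\varphi_3,$$
and such that the integral on the left initially equals $\int\rho^{in}u^{in}\cdot\varphi$. The flow preserves $\cC$ and volume, and the mass matrix is uniformly positive for fixed $n$. Hence Schauder's theorem gives a local solution. Testing with $u^n$ shows that $\int\frac12(\rho^n+\frac1n)|u^n|^2+(\rho^n-\rho_*)z$ is constant. It is at most $E^{in}$ by the Cauchy-Schwarz inequality, so the solution is global.

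Along a subsequence, $\rho^n\to\rho$, $\rho^nu^n\to m$ and $(\rho^n+\frac1n)u^n\otimes u^n\to\mathcal M$ weakly-$*$, while $\frac1nu^n\to0$ in $L^\infty_tL^2$. By convexity, $m=\rho u$ for some $u$, and $\cR:=\mathcal M-\rho u\otimes u\ge0$. The identities \eqref{mass} and \eqref{mom} are linear in these quantities and pass to the limit, and \eqref{energy} follows by lower semicontinuity. \qed

\section{Construction of the comparison flow}\label{sec:app}

In this section, $w^\pm$ are as in Theorem \ref{criterion}, and
$$N=\ep^{-a},\qquad\delta=\omega(N^{-1})+N^{-1}.$$
We write $f=\cO(\ep^k)$ if $|f|\le\ep^k\mathfrak e(\theta,X)$, where $\sup_\theta\|\mathfrak e\|_{L^2_X\cap L^\infty_X}\ls N^C$ and $C$ depends only on $D$. Only finitely many powers $N^C$ occur below. We fix $a$ so small that each of them is at most $\ep^{-\gamma/4}$, and we take $\ep$ small.

\subsection{Vector fields on the cross-section}

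\begin{lemma}\label{lem:fields}
$(i)$ The field $\nabla\Phi$ extends to a $C^{1,\gamma}$ field $V$ on $\overline D$, tangent to $\pa D$, with $\dv V=1$ and $V=(0,z+\textup{const})$ for $z\ge z_1$. The mean of $h:=\pa_zV_3|_\Gamma$ is $\bar h$.

$(ii)$ There are smooth fields $B,B'$ on $\overline D$, tangent to $\pa D$ and vanishing for $z\ge z_1$, with $C^2$-norms $\ls N^C$, such that $\dv B'=0$ and
$$\|\dv B-\Phi\|_{L^2(D_-)}+\|B_3-(\Phi-\beta)\|_{L^\infty(\Gamma)}+\|B_3'-(h-\bar h)\|_{L^\infty(\Gamma)}\le N^{-4}.$$
\end{lemma}

\begin{proof}
Let $A(z)$ be the area of $D$ below height $z$. For $z>-z_0$, put $\mathsf y=(y-y_-)/b\in[0,1]$ and $V^0=\frac Ab(y_-'+\mathsf yb',1)$. This field has divergence one, is tangent to the walls, and has flux $A(z)$ through the level $z$. The same is true of $\nabla\Phi$ when $z<0$. Hence $\nabla\Phi-V^0=\nabla^\perp\psi$ for $-z_0<z<0$, where $\psi\in C^{2,\gamma}$ vanishes on both walls. In the coordinates $(\mathsf y,z)$, extend $\psi$ to $z>0$ by a higher order reflection in $z$ and a cut-off below $z_1$. It still vanishes on the walls, and we set $V=V^0+\nabla^\perp\psi$ for $z>0$. Differentiating $\int V_3\,dy=A(z)$ at $z=0$ gives $\int_\Gamma h\,dy+b'(0)=b(0)$. This proves $(i)$.

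For $(ii)$, cut off and mollify $\Phi$ at a scale which is a negative power of $N$, and correct the mean. This gives $\tilde\Phi\in C_c^\infty(D_-)$ of mean zero, with $\|\tilde\Phi-\Phi\|_{L^2}\le\frac13N^{-4}$ and $\|\tilde\Phi\|_{H^4}\ls N^C$. Bogovskii's operator \cite[Section III.3]{Ga} provides $B^0\in C_c^\infty(D_-)$ with $\dv B^0=\tilde\Phi$ and $\|B^0\|_{H^5}\ls N^C$.

By Green's formula, $\beta$ is the mean of $\Phi$ on $\Gamma$. Thus $\Phi-\beta$ and $h-\bar h$ are H\"older continuous functions of mean zero on $\Gamma$. They can be approximated uniformly within $\frac13N^{-4}$ by $\pa_y[g_1(\mathsf y)]$ and $\pa_y[g_2(\mathsf y)]$, where $g_j$ is smooth, $g_j(0)=g_j(1)=0$ and $\|g_j\|_{C^3}\ls N^C$. With a cut-off $\chi_0(z)$ equal to one near $0$, take $B=B^0+\nabla^\perp(\chi_0g_1)$ and $B'=\nabla^\perp(\chi_0g_2)$.
\end{proof}

We extend $\Phi$ to a $C^2$ function on $\R^2$ with compact support in $\{z<z_1\}$. For $(y,z)\in D$ with $z\le z_1$, let $y^*$ be the point of $\overline\Gamma$ nearest to $y$, so that $|y-y^*|\ls|z|$. Since $V_3=1$ on $\Gamma$, we have
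\begin{equation}\label{Taylor}
|V_3(y,z)-1-zh(y^*)|\ls|z|^{1+\gamma},\qquad|V-\nabla\Phi|\ls z_+ .
\end{equation}

\subsection{Approximate solutions of the Boussinesq system}
Let $\phi\ge0$ be a smooth function of integral one supported in $[-1,1]$, let $\phi_N=N\phi(N\cdot)$, and put
$$W^\pm(\theta,X)=(\phi_N*w^\pm)(\ep^2\theta,X\mp\theta).$$
By \eqref{KdV}, $\phi_N*w^\pm$ is $C^1$ in $\tau$ with values in each $H^n$, with norms bounded by powers of $N$.

\begin{lemma}\label{lem:Bous}
There are $\zeta,v$, of class $C^1$ in $\theta$ with values in each $H^n$, which satisfy \eqref{Bous} with $\|r_1\|_{L^2_X}+\|r_2\|_{L^2_X}\ls\Lambda\delta$, and
\begin{equation}\label{close}
\zeta=W^++W^-+\cO(\ep),\qquad v=W^+-W^-+\cO(\ep),\qquad r_1,r_2=\cO(1).
\end{equation}
The relations \eqref{close} may be differentiated any fixed number of times in $X$, and the first two also once in $\theta$.
\end{lemma}

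\begin{proof}
We use the classical interaction correctors (see, e.g., \cite{WW}) with a regularized antiderivative. The operator $\mathcal I=(\pa_X+\ep^2)^{-1}$ satisfies $\|\mathcal If\|_{L^\infty}\le\ep^{-1}\|f\|_{L^2}$, and so $\|\pa_X\mathcal If-f\|_{L^\infty}\le\ep\|f\|_{L^2}$. Define
$$k^\pm=\tfrac14\Big\{(2-\bar h)W_X^\pm\,\mathcal IW^\mp+\bar hW^+W^-+\tfrac{\bar h}2(W^\mp)^2+\beta W^\mp_{XX}\Big\}=\cO(\ep^{-1}),$$
and let $f^\pm=W^\pm+\ep^2k^\pm$, $\zeta=f^++f^-$ and $v=f^+-f^-$. Adding and subtracting the equations \eqref{Bous}, we get
$$r_2\pm r_1=2\ep^{-2}(\pa_\theta\pm\pa_X)f^\pm+\big[\bar h\zeta v_X+v\zeta_X+\beta v_{XXX}\pm vv_X\big].$$
Up to $\cO(\ep)$, the bracket equals $\pm(\alpha W^\pm W_X^\pm+\beta W^\pm_{XXX})\mp\Theta^\pm$, where
$$\Theta^\pm=(2-\bar h)W_X^\pm W^\mp+\bar hW^\pm W_X^\mp+\bar hW^\mp W^\mp_X+\beta W^\mp_{XXX}.$$
Since $(\pa_\theta\pm\pa_X)W^\pm=\cO(\ep^2)$ and $(\pa_\theta\pm\pa_X)W^\mp=\pm2W^\mp_X+\cO(\ep^2)$, we also have $2(\pa_\theta\pm\pa_X)k^\pm=\pm\Theta^\pm+\cO(\ep)$. Hence, by \eqref{KdV},
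$$r_2\pm r_1=\mp\tfrac\alpha2\,\pa_X\big\{\phi_N*(w^\pm)^2-(\phi_N*w^\pm)^2\big\}+\cO(\ep),$$
with the first term evaluated at $(\ep^2\theta,X\mp\theta)$. As in \cite{CET}, we write
$$\phi_N*w^2-(\phi_N*w)^2=\int_\R\phi_N(Y)\big(w(\cdot-Y)-w\big)^2dY-(\phi_N*w-w)^2 .$$
The derivative of the right hand side is $\ls\|w_X\|_{L^\infty}\,\omega(N^{-1})$ in $L^2$, which completes the proof.
\end{proof}

Since $\|w\|_{L^\infty}\ls\|w\|_{L^2}+\|w_X\|_{L^\infty}$, the lemma also gives
\begin{equation}\label{bounds}
|v|+|v_X|+|v_\theta|+|\zeta_X|+|\zeta_\theta|\ls\Lambda,\qquad\|\zeta_{XXX}\|_{L^2_X}+\|v_{XXX}\|_{L^2_X}+\|\zeta v_X\|_{L^2_X}\ls N^3 .
\end{equation}

\subsection{The comparison flow}
Fix an even $\chi\in C_c^\infty(\R)$ equal to one near $0$, and put $Z=\ep(z-z_1)$. We extend $v$ into the air by
$$\tilde v=v\quad(Z\le0),\qquad\tilde v=\chi(Z)\,\chi(-iZ\pa_X)v\quad(Z>0).$$
This function is smooth in $(X,Z)$ and vanishes for large $Z$. The multipliers with symbols $\chi^{(j)}(Z\xi)$ and $Z\xi\chi^{(j)}(Z\xi)$ are bounded by the Hardy-Littlewood maximal function, uniformly in $Z$. Therefore $\tilde v$ and its derivatives (with at most one in $\theta$) are $\cO(1)$, and by \eqref{bounds},
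\begin{equation}\label{air}
|\nabla_{\theta,X,Z}\tilde v|+Z_+|\nabla_{X,Z}\nabla_{\theta,X,Z}\tilde v|\ls\Lambda .
\end{equation}
With $Q=\tilde vV-\ep^2v_{XX}B$, we define
\begin{equation}\label{ansatz}
\boxed{\quad U=\big(\ep^2\dv_{y,z}Q,\ -\ep^3Q_X+\ep^5\zeta v_XB'\big),\qquad\Pi=\ep^2\zeta-\ep^4\zeta_{XX}\Phi .\quad}
\end{equation}
The field $U$ is $C^1$, divergence free and tangent to the walls. Multiplying $Q$ and $\zeta v_X$ by $\chi(x/L)$ turns it into a test field. Letting $L\to\infty$ shows that $(U,\Pi)$ is a comparison flow. Note also that $P_z\le-\frac12$, that $U,\Pi=\cO(\ep^2)$, and that $-P\sim z$ for $z\ge\ep$.

\begin{proposition}\label{prop:res}
For a.e.\ $t$, there is $g=g(x)\ge0$ such that
\begin{gather}
|\nabla U|\ls\ep^3\Lambda,\qquad|G|\ls\ep^3\Lambda|P|+g,\qquad|F|^2\ls\ep^6\Lambda^2|P|\ \text{ for }z\ge\ep,\label{res1}\\
\|F\|_{L^2(\cC\cap\{z<\ep\})}+\|g\|_{L^2_x}\ls\ep^{\frac92}\Lambda\delta .\label{res2}
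\end{gather}
Moreover, for a.e.\ $t$ and for the initial data,
\begin{equation}\label{equiv}
\ep^{-3}\cE+\delta^2\sim d_\ep^2+\delta^2 .
\end{equation}
\end{proposition}

\begin{proof}
\textbf{(Step 1. The region $z\ge z_1$)} Here $\ep V_3=Z+O(\ep)$, $\Pi=\ep^2\zeta$ and
$$U=\big(\ep^2(\tilde v+\ep V_3\tilde v_Z),\ 0,\ -\ep^3V_3\tilde v_X\big).$$
By \eqref{air}, $|\nabla_{t,x,y,z}U|\ls\ep^3\Lambda$ and $|U_3|\ls\ep^3\Lambda z$. Hence $|F|\ls\ep^3\Lambda$ and $|G|\ls\ep^3\Lambda z$, and \eqref{res1} holds in this region.

\medskip\noindent
\textbf{(Step 2. The momentum equation for $z\le z_1$)} Now
$$U_1=\ep^2v-\ep^4v_{XX}\dv B,\qquad(U_2,U_3)=-\ep^3v_XV+\ep^5(v_{XXX}B+\zeta v_XB'),$$
so that $|\nabla U|\ls\ep^3\Lambda$. By \eqref{Bous}, $v_\theta=-\zeta_X+\cO(\ep^2)$ and $\zeta_\theta=-v_X+\cO(\ep^2)$, also after differentiation in $X$. Inserting \eqref{ansatz} into \eqref{FG}, we find
$$F_1=\ep^5\big\{r_1+\zeta_{XXX}(\dv B-\Phi)\big\}+\cO(\ep^7),\qquad(F_2,F_3)=\ep^4\zeta_{XX}(V-\nabla\Phi)+\cO(\ep^6).$$
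For $z<0$, we have $V=\nabla\Phi$. Thus Lemmas \ref{lem:fields} and \ref{lem:Bous}, \eqref{bounds} and $dx=\ep^{-1}dX$ give $\|F\|_{L^2(z<0)}\ls\ep^{9/2}\Lambda\delta$. For $0<z\le z_1$, \eqref{Taylor} gives $|F|\le(z+\ep)\cO(\ep^4)$. The layer $0<z<\ep$ therefore contributes $\ls\ep^5N^C$ to the $L^2$-norm, and $|F|^2\ls\ep^6z$ for $z\ge\ep$.

\medskip\noindent
\textbf{(Step 3. The kinematic condition for $z\le z_1$)} In the same way,
$$G=\ep^3(\zeta_\theta+v_XV_3)+\ep^5\big\{v\zeta_X+v_{XXX}(\Phi-B_3)-\zeta v_XB_3'\big\}+\cO(\ep^7).$$
By the second equation in \eqref{Bous}, this equals
$$\ep^5r_2+\ep^3v_X\big[V_3-1-\ep^2\zeta h(y^*)\big]+\ep^5v_{XXX}\big[\Phi-\beta-B_3\big]+\ep^5\zeta v_X\big[h(y^*)-\bar h-B_3'\big]+\cO(\ep^7).$$
Since $z=\ep^2\zeta-P+\cO(\ep^4)$, \eqref{Taylor} bounds the first bracket by $C|P|+\cO(\ep^{2+2\gamma})$. Comparing with the point $(y^*,0)$, Lemma \ref{lem:fields} bounds the other two brackets by $N^{-4}+CN^C(|P|+\ep^2)$. So the estimate for $G$ holds with
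$$g=\ep^5\big\{|r_2|+N^{-4}(|v_{XXX}|+|\zeta v_X|)+\cO(\ep^{2\gamma})\big\},$$
and \eqref{res2} follows from Lemma \ref{lem:Bous} and \eqref{bounds}.

\medskip\noindent
\textbf{(Step 4. Equivalence of the distances)} By \eqref{close}, $\sup_{y,z}|\Pi-\zeta_w|$ is $\ls\ep^{3/2}\delta$ in $L^2_x$. Hence, by \eqref{pot2}, each of $\int e(P)$ and $\int e(\zeta_w-z)$ is at most twice the other plus $C\ep^3\delta^2$. Next, consider $\int\rho|U-\rho_*v_we_1|^2$. The region $z<0$ contributes $\ls\ep^3\delta^2$ by \eqref{close}, and the layer $0<z<\ep$ contributes $\ls\ep^4N^C\ls\ep^3\delta^2$. For $z\ge\ep$, we have $\rho|U|^2\ls\rho|P|=e(P)$. This proves \eqref{equiv}.
\end{proof}

\section{Proof of the main result}\label{sec:proof}

\subsection{Proof of Theorem \ref{criterion}}
We estimate the three terms in Proposition \ref{prop:rel} by Proposition \ref{prop:res}. The first is $\ls\ep^3\Lambda\cE$, because $\cR\ge0$. For the second, the Cauchy-Schwarz inequality gives
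$$\int\rho|u-U||F|\ls\cE^{\frac12}\big(\ep^{\frac92}\Lambda\delta+\ep^3\Lambda\cE^{\frac12}\big).$$
For the third, \eqref{pot1} with $\kappa=\ep^3\Lambda$ gives $\int|\bar\rho-\rho||G|\ls\ep^3\Lambda\cE+\ep^6\Lambda\delta^2$. Altogether,
$$\cE(t)\le\cE(0)+C\int_0^t\ep^3\Lambda(\ep^3t')\big(\cE(t')+\ep^3\delta^2\big)\,dt'.$$
Gronwall's inequality and \eqref{equiv} complete the proof. \qed

\subsection{Proof of Theorem \ref{main}}
We use three known facts about \eqref{KdV}.
\begin{enumerate}
\item The norm $\|w^\pm(\tau)\|_{H^{3/4}}$ is bounded for all time in terms of $R$ \cite{KVZ}.
\item On every time interval of a length depending only on $R$, $w^\pm$ is bounded in the Fourier restriction space with regularity $\frac34$ and modulation exponent greater than $\frac12$ \cite{KPV96}.
\item The Strichartz estimate $\||\pa_X|^{1/4}e^{\tau\pa_X^3}f\|_{L^4_\tau L^\infty_X}\ls\|f\|_{L^2}$ holds \cite{KPV91}.
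\end{enumerate}
By the transfer principle, (2) and (3) bound $w^\pm_X$ in $L^4_\tau L^\infty_X$ on each of these intervals. Hence $\int_0^\tau\Lambda\ls1+\tau$. By (1), $\omega(\lambda)\ls\lambda^{3/4}$. Since the constants in Theorem \ref{criterion} do not depend on $T$, we obtain $(i)$, with $a$ replaced by $\frac34a$.

For $(ii)$, let $w=(w^+,w^-)$ and $\tilde w$ be two pairs of KdV solutions. By \eqref{pot2}, the corresponding distances satisfy
\begin{equation}\label{triangle}
d_\ep[w](t)\ls d_\ep[\tilde w](t)+\|(w-\tilde w)(\ep^3t)\|_{L^2}.
\end{equation}
For $\tilde w_0\in H^{3/4}\times H^{3/4}$, let $\tilde C$ be its constant in \eqref{main est}. For $j\ge1$, let $O_j(\tilde w_0)$ be the set of $w_0\in L^2\times L^2$ such that
$$\tilde Ce^{\tilde Cj}\|w_0-\tilde w_0\|_{L^2}+\sup_{0\le\tau\le j}\|(w-\tilde w)(\tau)\|_{L^2}<\tfrac1j .$$
This set contains $\tilde w_0$, and it is open by well-posedness in $L^2$. Thus $\mathcal G=\bigcap_j\bigcup_{\tilde w_0}O_j(\tilde w_0)$ is a dense $G_\delta$ set containing $H^{3/4}\times H^{3/4}$. If $w_0\in\mathcal G$ and $d_\ep(0)\to0$, then \eqref{triangle} and $(i)$ give $\limsup_{\ep\to0}\|d_\ep\|_{L^\infty(0,T/\ep^3)}\ls\frac1j$ for every $j\ge T$. \qed

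\begin{remark}[Viscosity]
Suppose that the stress in \eqref{mom} also contains $-\nu(\nabla u+\nabla u^T)$, with a variable viscosity $0\le\nu\le\ep^3$, and that \eqref{energy} includes the corresponding dissipation. By Young's inequality, the new terms in Proposition \ref{prop:rel} are at most $C\ep^3\|\nabla U\|_{L^2}^2\ls\ep^7N^C\ls\ep^6\delta^2$. Hence Theorem \ref{main} also holds for such Leray solutions with free-slip walls.
\end{remark}

\section{Failure of the limit below $H^{3/4}$}\label{sec:sharp}

In this section, the canal is rectangular and all flows are independent of $y$. We work in the $(x,z)$-plane, with the bottom at $z=-1$, and compute energies per unit width. The equation \eqref{KdV} for $w^+$ reads $w_\tau+(\frac34w^2+\frac16w_{XX})_X=0$. We write $\|\cdot\|$ for the norm of $L^2(\R)$.\subsection{A cascade for the forced KdV equation}
The function $\mu$ below will play the role of the Reynolds stress. The inequality \eqref{budget} says that it is paid for by the energy which the wave has already lost.

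\begin{lemma}\label{lem:cascade}
Let $0\le s<\frac34$. There is a nonzero $w_0\in H^s$ with the following property. For every $\lambda>0$, there are real $w,J\in C^\infty([0,3];\mathcal S(\R))$ such that
$$w_\tau+J_X=0,\qquad\frac d{d\tau}\int_\R J\,dX=0,\qquad\|w(0)-w_0\|+\sup_{1\le\tau\le3}\|w(\tau)\|\le\lambda,$$
and such that $\mu:=J-\frac34w^2-\frac16w_{XX}$ satisfies
\begin{equation}\label{budget}
\|\mu(\tau)\|_{L^1}<\|w_0\|^2-\|w(\tau)\|^2\qquad\text{for all }\tau\in[0,3].
\end{equation}
\end{lemma}

\begin{proof}
\textbf{(Step 1. Wave packets)} Fix $s'\in(s,\frac34)$. For $k\ge1$, set
$$N_k=K^{k+k_0},\qquad A_k=N_k^{-s'},\qquad I_k=[2^{-k},2^{1-k}],\qquad\ell_k=(2^{-k}N_k)^{\frac12}.$$
We will take $K$ large, with $K^{3/4-s'}\ge2$, and then $k_0$ large. Implicit constants do not depend on $K$ or $k_0$. Fix a nonzero real function $\phi_0$ with $\hat\phi_0\in C_c^\infty(-1,1)$, and let $S(\tau)=e^{-\tau\pa_X^3/6}$. Define
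$$f_k(\tau)=c_kS(\tau-2^{-k})\big[\phi_0(X/\ell_k)\cos(N_kX)\big],$$
with $c_k>0$ chosen so that $\|f_k\|=A_k$. Its Fourier support lies in $||\xi|-N_k|\le\ell_k^{-1}$. For $\tau\in I_k$, the phase $(\tau-2^{-k})\xi^3/6$, minus its tangent line at $\pm N_k$, is bounded in $C^2$ as a function of $\ell_k(\xi\mp N_k)\in[-1,1]$. Hence $\|\pa_X^{-1}f_k(\tau)\|_{L^1}\ls A_k\ell_k^{1/2}/N_k$.

Let $\vartheta_k$ be smooth and nonincreasing, equal to $1$ to the left of $I_k$ and to $0$ to its right, with $|\vartheta_k'|\le2^{k+1}$. Then $\mu_k=-\vartheta_k'\pa_X^{-1}f_k$ is supported in $\tau\in I_k$, is a Schwartz function of mean zero, and satisfies
\begin{equation}\label{muk}
\|\mu_k\|_{L^1}\le CA_k(2^{-k}N_k)^{-\frac34}\le\tfrac1{16}A_{k+1}^2 .
\end{equation}
The last inequality holds for all $k$ once $k_0$ is large, because $2^{3k/4}N_k^{s'-3/4}\le K^{-k_0(3/4-s')}$. This is where $s<\frac34$ is used.

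\medskip\noindent
\textbf{(Step 2. The nonlinear solutions)} Let $w_n$ be the Schwartz solution of
$$\pa_\tau w_n+\pa_X\big(\tfrac34w_n^2+\tfrac16\pa_X^2w_n\big)=\sum_{k\le n}\vartheta_k'f_k,\qquad w_n=0\ \text{ for }\tau\ge1 .$$
Then $w_n=w_{n-1}$ for $\tau\ge2^{1-n}$, where for $n=1$ we read $w_{n-1}$ as zero. Moreover, $\|w_n\|\le A:=\sum_kA_k$, which is small when $k_0$ is large. The quantity $\int_\R(\frac1{12}(\pa_Xw_n)^2-\frac14w_n^3+w_n^2)\,dX$ is therefore comparable to $\|w_n\|_{H^1}^2$. It is conserved by the unforced equation, so its derivative is bounded by $C\|w_n\|_{H^1}$ times the $H^1$-norm of the forcing. This gives
\begin{equation}\label{H1}
\|w_n(\tau)\|_{H^1}\ls\sum_{k\le n}N_kA_k\ls N_nA_n .
\end{equation}

Let $\mathcal K_\tau$ be the KdV flow. By the contraction argument of \cite{Bo,KPV96}, it is analytic near zero in $L^2$, and $\|D\mathcal K_\tau(f)-S(\tau)\|_{L^2\to L^2}\ls\|f\|$ for $|\tau|\le1$. For $0\le\tau\le2^{1-n}$, we differentiate $\tau'\mapsto\mathcal K_{\tau-\tau'}(w_n(\tau'))$ to obtain
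\begin{equation}\label{increment}
w_n(\tau)-w_{n-1}(\tau)=\int_{2^{1-n}}^\tau D\mathcal K_{\tau-\tau'}(w_n(\tau'))\,\vartheta_n'(\tau')f_n(\tau')\,d\tau'=\vartheta_n(\tau)f_n(\tau)+O_{L^2}(AA_n).
\end{equation}
Interpolating with \eqref{H1}, we get $\|w_n(0)-w_{n-1}(0)\|_{H^s}\ls N_n^{s-s'}$. Hence $w_n(0)$ converges in $H^s$, and we define $w_0$ as its limit.

\medskip\noindent
\textbf{(Step 3. The energy gap)} By \eqref{H1} and the Fourier support of $f_n$, we have $|\langle w_{n-1},f_n\rangle|\ls K^{s'-1}A_n^2$. Together with \eqref{increment}, this shows that on $I_n$,
$$\frac d{d\tau}\|w_n\|^2=2\vartheta_n'\langle w_n,f_n\rangle=2A_n^2\vartheta_n'\,(\vartheta_n+\varrho),\qquad|\varrho|\le C(A+K^{s'-1})\le\tfrac14 .$$
Integrating, we find
$$\|w_n(2^{-n})\|^2-\|w_n(\tau)\|^2\ge A_n^2\big(1-\vartheta_n(\tau)\big)\big(\tfrac12+\vartheta_n(\tau)\big)\qquad(\tau\in I_n).$$
The right hand side is nonnegative, and it equals $\frac12A_n^2$ at $\tau=2^{1-n}$. Also, $\|w_n\|$ is constant on $[0,2^{-n}]$. Summing over the stages shows that $w_0\ne0$, and that $\mathfrak d(\tau):=\|w_0\|^2-\|w_n(\tau)\|^2$ satisfies
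$$\mathfrak d\ge\tfrac12A_{k+1}^2\ \text{ on }I_k\ \ (k\le n),\qquad\mathfrak d\ge\tfrac12A_{n+1}^2\ \text{ on }[0,3].$$
By \eqref{muk}, $\|\sum_{k\le n}\mu_k\|_{L^1}\le\frac18\mathfrak d$ at all times.

\medskip\noindent
\textbf{(Step 4. Correction of the momentum)} Choose $n$ with $\|w_n(0)-w_0\|\le\frac\lambda2$. Let $\phi_{1/L}=L^{-1}\phi(\cdot/L)$, with $\phi$ as in Section \ref{sec:app}, and put
$$w=w_n-\tfrac34\phi_{1/L}'\int_0^\tau\mathfrak d\,d\tau',\qquad J=\tfrac34w_n^2+\tfrac16\pa_X^2w_n+\sum_{k\le n}\mu_k+\tfrac34\mathfrak d\,\phi_{1/L}.$$
Then $w_\tau+J_X=0$ and $\int_\R J\,dX=\frac34\|w_0\|^2$. As $L\to\infty$, we have $w-w_n\to0$ in $L^2\cap W^{2,1}$, and so $\|\mu\|_{L^1}\le(\frac18+\frac34)\mathfrak d+o(1)$ uniformly in $\tau$. Since $\min\mathfrak d>0$, it suffices to take $L$ large.
\end{proof}

\subsection{Lifting to water waves}
Fix $w,J$ as in Lemma \ref{lem:cascade}, and evaluate them at $(\tau,X)=(\ep^3t,\ep(x-t))$. Here $O(\ep^k)$ denotes $\ep^k$ times a function which is uniformly Schwartz in $X$ and uniformly smooth in $z$, or a number of size $\ep^k$. The constants may depend on $w$ and $J$. Set
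$$\eta=\ep^2w,\qquad H=1+\eta,\qquad j=\ep^2w+\ep^4J,\qquad c=j/H,\qquad\bar u=\big(c,-(1+z)c_x\big),$$
and let $\Omega(t)=\{-1<z<\eta\}$. This is the columnar flow of Green and Naghdi \cite{GN}. The field $\bar u$ is divergence free and tangent to the bottom. It transports $\Omega(t)$ exactly, because $\eta_t+j_x=0$.

\begin{lemma}\label{lem:lift}
For small $\ep$, there are bounded continuous $\cR>0$ and $p$ on $\{0\le t\le3/\ep^3,\ (x,z)\in\Omega(t)\}$, with $p=0$ on the free surface, such that $(\one_\Omega,\bar u,\one_\Omega\cR)$ satisfies \eqref{Euler} with the additional stress $\one_\Omega\cR$. It satisfies \eqref{mass} and \eqref{mom}, and its energy is $E(t)=\ep^3\|w_0\|^2$ for all $t$.
\end{lemma}

\begin{proof}
The acceleration $\bar u_t+\bar u\cdot\nabla\bar u$ is $(\mathfrak a_1,(1+z)\mathfrak a_3)$, where
$$\mathfrak a_1=c_t+cc_x=-\eta_x+O(\ep^5),\qquad\mathfrak a_3=c_x^2-c_{xt}-cc_{xx}=\ep^4w_{XX}+O(\ep^6).$$
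Since $\int_\R J\,dX$ is constant, $\pa_X^{-1}J_\tau$ is a Schwartz function, and $-\pa_x^{-1}j_t=\ep^2w+2\ep^4J-\ep^6\pa_X^{-1}J_\tau$. Therefore
$$m:=-\pa_x^{-1}j_t-\frac{j^2}H-\eta-\frac{\eta^2}2-\frac{\mathfrak a_3H^3}3=2\ep^4\mu+O(\ep^6).$$
Put $p_0=\eta-z+\frac12\mathfrak a_3(H^2-(1+z)^2)$, and define a symmetric tensor $\sigma$ by
$$\sigma_{11}=p_0+\frac{2(\eta-z)}{H^2}\,m,\qquad\sigma_{13}=\int_z^\eta(\mathfrak a_1+\pa_x\sigma_{11})\,dz',\qquad\sigma_{33}=p_0+\int_z^\eta\pa_x\sigma_{13}\,dz'.$$
Then $\bar u_t+\bar u\cdot\nabla\bar u+\dv\sigma=-e_3$ in $\Omega(t)$, and $\sigma=0$ on the free surface. The choice of $m$ gives
$$\pa_x\int_{-1}^\eta\sigma_{11}\,dz=-j_t-(j^2/H)_x=-H\mathfrak a_1,$$
so that $\sigma_{13}=0$ on the bottom. Hence \eqref{mom} holds with the stress $\one_\Omega\sigma$.

We have $\sigma_{13}=O(\ep^5)$ and $\sigma_{33}=p_0+O(\ep^6)$. Thus the operator norm of the traceless part $\sigma^\circ$ satisfies
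$$\int_{\Omega(t)}|\sigma^\circ|\,dxdz=\frac12\int_\R|m|\,dx+O(\ep^4)=\ep^3\|\mu\|_{L^1}+O(\ep^4).$$
Define
$$\cR=\sigma^\circ+\big(|\sigma^\circ|+\kappa(t)(\eta-z)e^{-X^2}\big)\mathrm{Id},\qquad p=\tfrac12\tr(\sigma-\cR),$$
so that $\sigma=\cR+p\,\mathrm{Id}$. For $\kappa=0$, the energy is $\ep^3(\|w\|^2+\|\mu\|_{L^1})+O(\ep^4)$. By \eqref{budget}, there is a continuous $\kappa(t)>0$ which raises it to exactly $\ep^3\|w_0\|^2$. Then $\cR$ is positive definite in $\Omega(t)$.
\end{proof}

\subsection{Proof of Theorem \ref{sharp}}
We use the subsolution criterion of De Lellis and Sz\'ekelyhidi in its local form; see \cite[Proposition 3.3 and Section 4]{DS}, \cite[Theorem 1.3]{Sz} and, for the oscillation lemma on a continuous background, \cite{DFM}. The construction adds perturbations compactly supported in a cube and uses no equation for $\bar u$. A general open set is a countable union of disjoint cubes, up to a null set.

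\begin{lemma}[Subsolution criterion]\label{lem:DS}
Let $\mathcal U\subset\R_t\times\R^2$ be open. Let a vector field $\bar u$ and a positive definite matrix field $\cR$ be bounded and continuous on $\mathcal U$. Then there are a bounded vector field $\tilde u$ and a bounded traceless symmetric matrix field $M$, both vanishing outside $\mathcal U$, such that $\dv\tilde u=0$ and $\tilde u_t+\dv M=0$ in the sense of distributions on $\R\times\R^2$, and
$$(\bar u+\tilde u)\otimes(\bar u+\tilde u)=\bar u\otimes\bar u+\cR+M\qquad\text{a.e. in }\mathcal U .$$
\end{lemma}

Apply this to the flow of Lemma \ref{lem:lift}, with $\mathcal U=\{0<t<3/\ep^3,\ (x,z)\in\Omega(t)\}$, and put $u=\bar u+\tilde u$. Then $(\one_\Omega,u,p)$ is a weak solution of \eqref{Euler}, with no Reynolds stress. Since $|u|^2=|\bar u|^2+\tr\cR$, the velocity is bounded, and the energy equals $\ep^3\|w_0\|^2$ for a.e.\ $t$.

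For a.e.\ $t$, the flux $\int\tilde u_1\,dz$ is independent of $x$ and square integrable, so it vanishes. Only $\bar u_3=O(\ep^3)$ then contributes to $\int\bar u\cdot\tilde u$, and we obtain
$$\int_{\Omega(t)}|\tilde u|^2=\int_{\Omega(t)}\big(\tr\cR-2\bar u\cdot\tilde u\big)=2\ep^3\big(\|w_0\|^2-\|w(\ep^3t)\|^2\big)+O(\ep^4).$$
Choose $t_0\in(0,1)$ at which this identity and the energy identity hold, and at which $u$ agrees with its weakly continuous representative. We take $t_0$ as the initial time. The resulting solution satisfies Definition \ref{def:sol} with equality in \eqref{energy}. For the profiles $(w_0^+,w_0^-)=(w_0,0)$ and $\lambda\le1$, Lemma \ref{lem:cascade} gives
$$\limsup_{\ep\to0}d_\ep(0)^2\ls\lambda,\qquad\sup_{1\le\ep^3t\le2}\ep^{-\frac32}\|\eta(t)\|_{L^2}\le\lambda,$$
where the first constant depends only on $w_0$ and the width of the canal. Letting $\lambda=\lambda(\ep)$ tend to zero sufficiently slowly completes the proof. \qed

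\end{document}
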